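\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ii}{\mathbf{i}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\ord}{ord}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Superquadratic Growth of Saddle Connections]{Superquadratic Growth of Saddle Connections on Convex Flat Cone Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Masur, the number of saddle connections of length at most $R$ on a translation surface grows quadratically. Katok conjectured that, in a polygon with arbitrary angles, the number of generalized diagonals of length at most $R$ is $O(R^{2+\varepsilon})$ for every $\varepsilon>0$.

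In this paper, we disprove this conjecture. We show that there is a constant $c>0$ such that, for every large $n$, there are convex $n$-gons for which this number is not $O(R^{2+c})$. They are Baire generic in an explicit family, and the same holds for convex flat cone spheres.

The proof builds a reversible counter machine out of nearly aligned saddle connections, and uses Teichm\"uller dynamics to find this machine in a dense set of rational polygons.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Flat Cone Spheres and Polygons}
A \textbf{flat cone sphere} is a sphere with a flat metric that has conical singularities at labeled points $x_1,\ldots,x_n$. We write the cone angle at $x_i$ as $2\pi(1-k_i)$ and call $k_i$ the \textbf{curvature}, so that $\sum k_i=2$. The sphere is \textbf{convex} if all the $k_i$ are positive. The spheres with a given curvature vector $\underline k$, up to scaling, form a moduli space $\mathbb P\Omega(\underline k)\simeq\mathcal M_{0,n}$; see~\cite{Tro,Fu}.

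Gluing a convex polygon $G$ to its mirror image gives a convex flat cone sphere $X_G$, the \textbf{pillowcase} of $G$. Its curvatures are the exterior angles of $G$ divided by $\pi$.

\subsection{Counting Saddle Connections}
A \textbf{saddle connection} is a geodesic segment that meets the singularities exactly at its endpoints. Let $N^{sc}(X,R)$ be the number of saddle connections on $X$ of length less than $R$. Up to a factor two and the sides of $G$, the function $N^{sc}(X_G,R)$ counts the \textbf{generalized diagonals} of $G$, that is, the billiard paths from a corner to a corner.

\smallskip
\noindent\textit{\textbf{Rational angles.}}
If the curvatures are rational, then $X$ has a finite cover that is a translation surface. Masur~\cite{Ma1,Ma2} proved that $N^{sc}(X,R)$ then lies between two positive multiples of $R^2$ for large $R$. Finer asymptotics were obtained in~\cite{EM,EMM}.

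\smallskip
\noindent\textit{\textbf{Irrational angles.}}
Katok~\cite{Kat} proved that the growth is subexponential in every polygon. He conjectured that Masur's exponent is correct in general:
\begin{equation}\label{equ:katok}
N^{sc}(X_G,R)=O(R^{2+\varepsilon})\quad\text{for every polygon $G$ and every $\varepsilon>0$};
\end{equation}
see~\cite{Kat2,Sch} and the survey~\cite{Gut} for this problem. Scheglov~\cite{Sch} obtained the bound $O(\exp R^{\varepsilon})$ for almost every triangle. Kr\"uger, Nogueira and Troubetzkoy~\cite{KNT} showed that a Baire generic polygon has quadratic growth along a sequence of lengths.

Fu~\cite{Fu} studies the counting problem over a whole moduli space. He assumes that the \textbf{curvature gap} $\min_I|1-\sum_{i\in I}k_i|$ is positive. Then the Siegel--Veech transform $N^{sc}(\cdot,R)$, evaluated on area-one spheres, is bounded on $\mathbb P\Omega(\underline k)$, and he proves that its integral against Thurston's measure is piecewise analytic in $R$. The uniform bound used there is exponential in $R$, and the true growth rate is left open.

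\subsection{Main Results}
Given a prime $b$ and $n>2b$, let $\mathcal X_n$ be the manifold of flat cone spheres, up to orientation-preserving isometry, with
\begin{equation}\label{equ:family}
k_1=\frac1b,\qquad 0<k_i<\frac1b\quad\text{for }2\le i\le n.
\end{equation}
Let $\mathcal P_n\subset\mathcal X_n$ be the submanifold of pillowcases of convex $n$-gons.

\begin{theorem}\label{thm:main}
There exist $c>0$, a prime $b$ and an integer $n_0$ with the following property. For every $n\ge n_0$, each of the spaces $\mathcal P_n$ and $\mathcal X_n$ contains a dense $G_\delta$ subset on which
$$
\limsup_{R\to\infty}\frac{N^{sc}(X,R)}{R^{2+c}}=\infty.
$$
In particular, the conjecture~\eqref{equ:katok} is false, even for convex polygons.
\end{theorem}

The \textbf{complexity} $p_G(m)$ is the number of sequences of $m$ sides of $G$ that are hit consecutively by some billiard path.

\begin{corollary}\label{cor:main}
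Let $c$, $b$ and $n$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item \textbf{Complexity:} For a Baire generic polygon $G$ in $\mathcal P_n$, the function $p_G(m)$ is not $O(m^{3+c})$.
\item \textbf{Siegel--Veech Transforms:} A Baire generic $\underline k$ satisfying~\eqref{equ:family} has positive curvature gap, and the norm of $N^{sc}(\cdot,R)$ in $L^\infty(\mathbb P\Omega(\underline k))$ is not $O(R^{2+c})$.
\end{enumerate}
\end{corollary}

\begin{remark}
The proof gives a very small $c$ and a very large $n_0$. It does not decide whether~\eqref{equ:katok} holds for triangles or for Lebesgue almost every polygon. It gives no lower bound for the number of periodic orbits.
\end{remark}

\subsection{Comparison with Earlier Constructions}
The closest earlier construction is due to Hooper~\cite{Ho1}. He perturbed lattice polygons to obtain irrational polygons with at least $R\log^kR$ periodic families. We use his infinite lattice surface~\cite{Ho2} as our source of orbits. The Baire category argument goes back to Zemlyakov and Katok~\cite{ZK}.

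Piecewise parabolic maps appear as small-angle models of polygonal billiards in~\cite{CP}. Computing with billiards is an idea of Fredkin and Toffoli~\cite{FT}, and we use Bennett's device~\cite{Ben} of erasing intermediate results by undoing a computation. Our argument for dense orbits of unfoldings is that of Mirzakhani and Wright~\cite{MW}; see~\cite{AA} for recent work on such orbit closures.

\subsection{Proof Strategy}
Suppose that some saddle connections meet at angles very close to $\pi$. To first order, a nearby geodesic is a particle with a height and a slope, which moves on a graph and chooses its next edge by the sign of its height. We call this system a \textbf{network}. The proof has four steps.

First, we study a particle that is kicked towards height zero at odd times. It has many periodic orbits, in the sense that the sum of their inverse squared periods diverges. Much weaker kicks at the even times reproduce the same system in a thin neighborhood of each of these orbits. Every such level multiplies the ratio of the count to $R^2$ by a constant as large as we wish.

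Second, these kicks require curvature at arbitrarily many scales, which a fixed number of singularities cannot supply. We therefore imitate the curvature with counters modulo a fixed integer. The main difficulty is that the counters of a deep level also record the passages of the particle at all the coarser levels. This gives a network with $K$ blocks of levels, called a \textbf{tower}.

Third, we simulate all the towers on one fixed graph, storing their state in the digits of the slope. The loss per level is an absolute constant, so the gain of the first step outweighs it.

Finally, we show that the fixed graph occurs, with independently adjustable parameters, on a dense set of rational spheres and polygons.

\subsection{Organization}
In Section~\ref{sec:background}, we define networks and recall the results that we quote.

In Section~\ref{sec:ruler}, we construct the hierarchy of periodic orbits.

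In Section~\ref{sec:tower}, we construct the towers.

In Section~\ref{sec:machine}, we simulate them on a fixed diagram.

In Section~\ref{sec:planting}, we realize this diagram on flat cone spheres.

In Section~\ref{sec:proof}, we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:main}.

\section{Notation and Background}\label{sec:background}

We write $\ii=\sqrt{-1}$, $\sgn0=0$ and $\Delta^2y_m=y_{m+1}-2y_m+y_{m-1}$.

\subsection{Networks}
A \textbf{diagram} $\Gamma$ is a finite set $E$ of \textbf{edges} with two injective partial maps $\sigma_+,\sigma_-$ from $E$ to $E$. Whenever $\sigma_\pm e$ is defined, the \textbf{link} $(e,\pm)$ joins the head of $e$ to the tail of $\sigma_\pm e$. The heads, the tails and the links form a graph whose components are paths and cycles. We call these components \textbf{open vertices} and \textbf{closed vertices}, respectively. The \textbf{degree} of a closed vertex is its number of heads.

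A diagram is \textbf{$b$-admissible} if it has exactly one closed vertex, this vertex has degree $b-1$, and neither $\sigma_+$ nor $\sigma_-$ has a cycle.

\begin{definition}
A \textbf{network} on $\Gamma$ assigns to each edge a length $\ell_e>0$, a \textbf{shift} $h_e\in\R$ and a \textbf{kick} $\kappa_e\in\R$. A particle that enters $e$ with height and slope $(y,v)$ leaves it with
$$
(y+\ell_ev+h_e,\ v+\kappa_e).
$$
If the new height has sign $\pm$, the particle enters $\sigma_\pm e$. It stops if the height is zero or the link does not exist. A \textbf{connection} is a trajectory that starts and ends at height zero. Its length is the sum of the lengths of its edges.
\end{definition}

A connection is determined by its first edge and its initial slope. It is also determined by its sequence of edges. We denote by $N(\Gamma,\ell,R)$ the maximum, over all shifts and kicks, of the number of connections of length at most $R$.

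\smallskip
\noindent\textit{\textbf{Convention.}} We allow a vertex to carry a \textbf{threshold} $\tau$, in which case the sign of $y-\tau$ is used there. This amounts to a change of the shifts of the adjacent edges.

\subsection{Realizations}
Let $\mathcal F$ be either $\mathcal X_n$ or $\mathcal P_n$, and let $\Gamma$ be $b$-admissible.

A \textbf{realization} of $\Gamma$ on $X\in\mathcal F$ is a family of oriented saddle connections $(\gamma_e)_{e\in E}$ with two properties. First, for each link $(e,\pm)$, the segment $\gamma_{\sigma_\pm e}$ starts where $\gamma_e$ ends, and they make an angle $\pi$ on the left for the sign $+$ and on the right for the sign $-$. Second, the closed vertex lies at $x_1$.

The saddle connections persist on nearby spheres. There they have lengths $\ell_e$, and each link has a \textbf{bend} $\beta(e,\pm)$. This is the small counterclockwise angle from the direction of $\gamma_e$ to that of $\gamma_{\sigma_\pm e}$, developed on the side of the link. The links of the closed vertex wind $b$ times around $x_1$, whose cone angle is fixed. Hence
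\begin{equation}\label{equ:closed}
\sum_e\big(\beta(e,+)-\beta(e,-)\big)=0,
\end{equation}
where $e$ runs over the edges whose head lies in the closed vertex. The realization is \textbf{free} if $(\ell,\beta)$ is a submersion at $X$ from $\mathcal F$ to the linear space defined by~\eqref{equ:closed}.

\begin{lemma}\label{lem:realization}
Suppose that $X\in\mathcal F$ has a free realization of $\Gamma$ with lengths $\ell$, and let $R>0$. Then there are $X'\in\mathcal F$ arbitrarily close to $X$ with
$$
N^{sc}(X',2R)\ge \frac{N(\Gamma,\ell,R)}{2|E|}.
$$
\end{lemma}

\begin{proof}
Take shifts and kicks that attain $N(\Gamma,\ell,R)$. For $e'=\sigma_\pm e$, set
$$
\beta(e,\pm)=-\varepsilon\big(\kappa_e-h_e/\ell_e+h_{e'}/\ell_{e'}\big).
$$
These numbers satisfy~\eqref{equ:closed}. For small $\varepsilon>0$, freeness gives a sphere $X'$ near $X$ with these bends and with lengths $\ell$.

Consider a connection with edges $e_1,\ldots,e_m$ and heights $y_0,\ldots,y_m$. Put $\bar v_j=(y_j-y_{j-1})/\ell_{e_j}$. The bend of its $j$-th link is $-\varepsilon(\bar v_{j+1}-\bar v_j)$. We can therefore develop the broken line $\gamma_{e_1}\cdots\gamma_{e_m}$ so that its $j$-th segment has direction $-\varepsilon\bar v_j$. Its $j$-th vertex then has ordinate $-\varepsilon y_j+O(\varepsilon^3)$.

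The chord joining the two endpoints stays within $O(\varepsilon)$ of the broken line, and passes each inner vertex on the side that was developed. For small $\varepsilon$ it meets no other singularity, so it is a saddle connection. It is no longer than the connection, and it makes an angle $\varepsilon\bar v_1+O(\varepsilon^3)$ with $\gamma_{e_1}$. Thus distinct connections with the same first edge give distinct oriented saddle connections.
\end{proof}

\subsection{Tools from Teichm\"uller Dynamics}
Let $\mathcal H$ be a connected stratum of translation surfaces $(Y,\omega)$ of genus $g$. Denote the set of zeros by $Z$, and the natural map by $p:H^1(Y,Z)\to H^1(Y)$. Let $H^1_\perp\subset H^1(Y;\R)$ be the symplectic complement of the \textbf{tautological plane} spanned by $\Re\omega$ and $\Im\omega$. We write $a_t=\operatorname{diag}(e^t,e^{-t})$, and $r_\theta$ for the rotation by $\theta$.

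\begin{lemma}\label{lem:orbitclosures}
Let $\mathcal M\subset\mathcal H$ be a $GL^+(2,\R)$-orbit closure.
\begin{enumerate}
\item \textup{\cite{EMM}} In period coordinates, $\mathcal M$ is locally a finite union of complex subspaces defined over $\R$. There are countably many such $\mathcal M$. If an area-one surface $Y$ has dense orbit, then the averages of $a_tr_\theta Y$ over $(t,\theta)\in[0,T]\times[0,2\pi]$ converge to the Masur--Veech probability measure.
\item \textup{\cite{Wri,Fil}} The flat bundle $p(T\mathcal M)$ is defined over a number field. Its distinct Galois conjugates are linearly independent, symplectically orthogonal, and compatible with the Hodge decomposition.
\item \textup{\cite[Theorem~1.1]{AW}} If $\dim_\C p(T\mathcal M)\ge g+2$, then $\mathcal M$ is $\mathcal H$ or a locus of holonomy double covers of quadratic differentials.
\end{enumerate}
\end{lemma}

Let $\mathbf G$ be the connected group of automorphisms of $H^1(Y,Z;\R)$ that are trivial on $\ker p$ and symplectic on $H^1(Y;\R)$.

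\begin{lemma}\label{lem:cocycle}
The Kontsevich--Zorich cocycle over $\mathcal H$ has the following properties.
\begin{enumerate}
\item \textup{\cite[Theorem~1.2 and Proposition~4.7]{EFW}} With the zeros labeled, the monodromy is Zariski dense in $\mathbf G$. The algebraic hull on $H^1(Y;\R)$ is $SL(2,\R)\times Sp(H^1_\perp)$, where the first factor acts on the tautological plane.
\item \textup{\cite{For,AV}} Its Lyapunov exponents on $H^1(Y;\R)$ are $\pm\lambda_i$, with $1=\lambda_1>\cdots>\lambda_g>0$.
\item \textup{\cite{For,AGY}} The element $a_t$ changes Hodge norms by a factor at most $e^{|t|}$. There is a continuous norm on $H^1(Y,Z;\R)$ that $a_t$ changes by a uniformly bounded factor for $|t|\le1$.
\end{enumerate}
\end{lemma}

\begin{lemma}[{\cite[Theorem~1.3]{BEW}}]\label{lem:bew}
Let $SL(2,\R)$ act on a continuous normed vector bundle $\mathbf H$, preserving an ergodic probability measure $\nu$ on the base. Assume that the norms of the $a_t$ are bounded for $|t|\le1$, and that $\mathbf H$ has no proper nonzero measurable invariant subbundle. Then every lift of $\nu$ to $\mathbb P(\mathbf H)$ that is invariant under the upper triangular group is carried by the top Lyapunov subspace.
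\end{lemma}

\section{Bridges and Ruler Orbits}\label{sec:ruler}

\subsection{Bridges}
\begin{definition}
Let $\ell\ge3$ be odd. A \textbf{bridge of length $\ell$} is a real sequence $z_0,\ldots,z_{2\ell}$ that vanishes exactly at its two ends, and satisfies $\Delta^2z_m=-\sgn z_m$ at odd $m$ and $\Delta^2z_m=0$ at inner even $m$.
\end{definition}

We extend a bridge to an odd, $4\ell$-periodic, piecewise linear function on $\R$. The equations then hold at all integers.

\begin{lemma}\label{lem:bridges}
The sum of $\ell^{-2}$ over all bridges diverges.
\end{lemma}

\begin{proof}
We use Hooper's surface~\cite{Ho2}. Let $Q^+$ be the convex hull of the points $(j,j^2)$, $j\in\Z$, and let $Q^-=-Q^+$. Glue each side of $Q^+$ to its negative by a translation. The map $-\mathrm{id}$ induces an involution whose regular fixed points are the midpoints of the sides.

The map $(x,y)\mapsto(x+1,y+2x+1)$ preserves $Q^+$, and extends to an affine automorphism commuting with the involution. The horizontal cylinders have heights $2j+1$ and circumferences $4j+2$, so their simultaneous Dehn twist is a second such automorphism. Together with $-\mathrm{id}$, the derivatives of these maps generate the level two congruence subgroup of $SL(2,\Z)$.

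Apply this group to the segment from $(-\frac12,\frac12)$ to $(\frac12,\frac12)$. For each coprime pair $(\ell,r)$ with $\ell$ odd and $r$ even, we obtain a segment of holonomy $(\ell,r)$ between two midpoints. Its interior contains no midpoint and no singularity.

Let $z$ be the signed vertical distance to the boundary, positive on $Q^+$ and negative on $Q^-$. The coordinate $x$ is well defined modulo one. Along the segment, $dz/dx$ is locally constant, except that it jumps by $-2\sgn z$ when $x$ is an integer. Sampling $z$ at $x\in\frac12\Z$ therefore gives a bridge of length $\ell$. The sides have odd slopes, so $2z_1\equiv r/\ell+1$ modulo $2$. For each odd prime $\ell$ we thus have at least $\ell-1$ bridges, and $\sum(\ell-1)\ell^{-2}$ diverges.
\end{proof}

\subsection{Ruler Orbits}
Fix a finite set $\mathcal B$ of bridges, of lengths at most $V$. For a word $w=(z^0,\ldots,z^{s-1})\in\mathcal B^s$, let $\ell(w)$ be the product of the lengths of its letters. Given $Q>1$, define
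$$
\phi(m)=Q^{-\ord_2m}\ \text{ if }2^s\nmid m,\qquad\phi(m)=0\ \text{ if }2^s\mid m.
$$

\begin{lemma}\label{lem:ruler}
Let $Q$ be sufficiently large in terms of $\mathcal B$. For each $s\ge1$ and $w\in\mathcal B^s$, there is a solution $y^w:\Z\to\R$ of
\begin{equation}\label{equ:ruler}
\Delta^2y_m=-\phi(m)\sgn y_m
\end{equation}
with the following properties.
\begin{enumerate}
\item It vanishes exactly at the multiples of $2^s\ell(w)$, and is odd about each of them.
\item The sums $j_m=\sum_{0<m'\le m,\ 2^s\nmid m'}\sgn y^w_{m'}$ satisfy $|j_m|\le Vs^2$.
\item Distinct words have distinct values $y^w_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\ell_i$ be the length of $z^i$, and put $L_i=2^i\ell_0\cdots\ell_{i-1}$. For $0\le i\le j<s$, let $f_{ji}(m)=\sgn z^i(m/L_i)$ if $L_i\mid m$ and $\ord_2m=j$, and let $f_{ji}(m)=0$ otherwise. This function is odd about every multiple of $L_{ji}=\operatorname{lcm}(2^j,L_{i+1})$. It has at most $V$ nonzero values between two consecutive multiples.

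Hence $\Delta^2y=-f_{ji}$ has a solution $y_{ji}$ that is odd about these multiples, and
$$
|y_{ji}|\le VL_{ji}\le3^{i-j}VL_{j+1}.
$$
Moreover $y_{jj}(m)=L_jz^j(m/L_j)$, and $L_{ji}\mid L_j$ for $i<j$. Set $y^w=\sum_{i\le j}Q^{-j}y_{ji}$. If $j<s$, $L_j\mid m$ and $L_{j+1}\nmid m$, then
$$
\left|Q^jL_j^{-1}y^w_m-z^j(m/L_j)\right|\le\sum_{r\ge1}2V(2V)^{r+1}Q^{-r}.
$$
For large $Q$, the right side is smaller than every nonzero $|z_m|$ with $z\in\mathcal B$. So $\sgn y^w_m=\sgn z^j(m/L_j)\ne0$. It follows that $\sum_if_{ji}(m)=\sgn y^w_m$ whenever $\ord_2m=j<s$. This proves~\eqref{equ:ruler} and~(1).

The partial sums of each $f_{ji}$ are bounded by $V$, which proves~(2).

Finally, $y^w_1$ determines $y^w$ by~\eqref{equ:ruler}. Once $z^0,\ldots,z^{i-1}$ are known, the signs of $y^w$ at the odd multiples of $L_i$ determine $\Delta^2z^i$, hence the bounded odd function $z^i$. This proves~(3).
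\end{proof}

\section{Towers}\label{sec:tower}

\noindent\textit{\textbf{Convention.}} In this section, we fix $\mathcal B$ and $V$. We take $Q=2^d$ as in Lemma~\ref{lem:ruler}, such that $\rho=d+2$ is a power of two. We then take $s$ sufficiently large, choose a prime $b$ with $4Vs^2<b<8Vs^2$, and put
$$
B=2(b-1),\qquad D=4^s,\qquad P=2^{s+1}D.
$$
Note that $4\mid B$. We also fix a nonempty set $\mathcal W\subset\mathcal B^s$, and put $\ell_{\max}=\max_{w\in\mathcal W}\ell(w)$. Constants $C$ may depend on all these data.

\smallskip
The goal of this section is the following theorem, whose networks are defined in Section~\ref{sec:deftower}.

\begin{theorem}\label{thm:tower}
For infinitely many $K$, the tower $\mathcal N_K$ has at least $(|\mathcal W|/3)^K$ connections of length at most $(P\ell_{\max})^K$.
\end{theorem}

\subsection{Schedules}
Consider $\rho$ counters $x=(x_0,\ldots,x_{\rho-1})$ with values in $\Z/B$. At step $u\ge1$, the counter of index $u\bmod\rho$ is \textbf{selected}, and a sign $\eta_u=\pm1$ is added to it. We write $x(u)$ for the resulting state.

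A \textbf{schedule} is a function $\psi:\Z/P\times(\Z/B)^\rho\to\{0,\pm1\}$ such that $\psi(u,x)$ does not depend on the counter selected at step $u$. A \textbf{run} is a sequence of steps in which $\eta_u=\psi(u,x(u-1))$ whenever this value is nonzero.

\begin{lemma}\label{lem:schedule}
There is a schedule $\psi$, vanishing exactly at the steps $u=Dm$ with $m\not\equiv2^s\pmod{2^{s+1}}$, with the following property. Let $w\in\mathcal B^s$ and $\xi\in\Z/B$. Consider any run with $x(0)=(0,\xi,\ldots,\xi,0)$ in which $\eta_{Dm}=\sgn y^w_m$ whenever $2^s\nmid m$.
\begin{enumerate}
\item The values $x_1(u),\ldots,x_d(u)$ depend only on $w$, $\xi$ and $u$. They are congruent to $\xi$ modulo $4$ when $D\mid u$.
\item For $T\in\C$, put $F_T(x)=\Re(T\ii^x)$. The measure
$$
\mu_T=\sum_{a=1}^d2^{-sa}\sum_{u>0,\ u\equiv a\bmod\rho}\big(F_T(x_a(u-1))+F_T(x_a(u))\big)\delta_u
$$
is the second derivative on $(0,\infty)$ of a function whose value at $Dm$ is $8\rho DF_T(\xi)y^w_m$ for all $m\ge0$.
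\end{enumerate}
\end{lemma}

\begin{proof}
Let $I_m=(Dm,D(m+1))$. Put $\chi_m=1$ if $2^s\nmid m$, and $\chi_m=0$ otherwise.

\smallskip
\noindent\underline{Reading $j_m$}:
At the steps that select $x_0$ and are not multiples of $D$, let $\psi=1$ in the first half of each period $P$ and $\psi=-1$ in the second half. At $u\equiv P/2$, let $\psi=1$. On $I_m$, the counter $x_0$ then differs from $S_m=\sum_{0<m'\le m}\eta_{Dm'}$ by a fixed function of $u\bmod P$. So $S_m\bmod B$ can be read from $x_0$ and $u\bmod P$.

The counter $x_{\rho-1}$ is selected $D/\rho$ times in $I_m$, and this number is even and at least $B$. Choose its signs, as a function of $m\bmod2^{s+1}$ and $S_m\bmod B$, so that their sum is $2(\chi_m-\chi_{m+1})S_m$ modulo $B$. By induction,
$$
x_{\rho-1}(Dm)+2\chi_mS_m\equiv2j_m\pmod B.
$$
Since $|2j_m|<B/2$, at every step in $I_m$ the integer $j_m$ is a function of $u\bmod P$, $x_0$ and $x_{\rho-1}$. The signs of the other counters may therefore depend on $j_m$. On states that do not encode an integer $|j_m|\le Vs^2$, we take these signs to be $+1$.

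\smallskip
\noindent\underline{Masses and moments}:
Fix $1\le a\le d$ and put $r_0=D/(2\rho)$. On $I_m$, the counter $x_a$ takes successive values $x^{(0)},\ldots,x^{(2r_0)}$, where $x^{(0)}\equiv\xi$ modulo $4$. A choice of signs is the same as a choice of $x^{(r)}-\xi$ modulo $4$, with the parity of $r$, for each $r\ge1$. Thus we can prescribe the signs in
$$
F_T(x^{(r)})=\pm F_T(\xi)\quad(r\text{ even}),\qquad F_T(x^{(r)})=\pm F_T(\xi+1)\quad(r\text{ odd}),
$$
independently of $T$ and $\xi$. We require $x^{(2r_0)}\equiv\xi$.

We omit the factor $2^{-sa}$ and measure time from $Dm$. An inner value $x^{(r)}$ contributes mass $2F_T(x^{(r)})$ to $\mu_T$, with center $a+(r-\frac12)\rho$. The two extreme values together contribute mass $2F_T(\xi)$ on $I_m$, with center $t_0=a+(r_0-\frac12)\rho$.

For odd $r$, repeat the pattern $+--+$, which has zero mass and zero first moment. For $r=r_0+2j$ with $|j|<r_0/2$, call the sign $c_j$. The total mass is then $2F_T(\xi)M_0$ and the moment about $t_0$ is $4\rho F_T(\xi)M_1$, where
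$$
M_0=1+\sum_jc_j,\qquad M_1=\sum_jjc_j.
$$
All even integers with $|M_0|\le r_0/4$ and $|M_1|\le r_0^2/16$ occur. Indeed, write $|M_1|/2$ as a sum of distinct integers $j\in[1,r_0/4]$, and put $c_{\pm j}=\pm\sgn M_1$ for these $j$. At least $r_0/4-1$ pairs remain. For these, put $c_j=c_{-j}$, and choose the common signs and $c_0$ to obtain $M_0$.

\smallskip
\noindent\underline{Producing the kicks}:
Write $\phi(m)=\sum_{a=1}^d\phi_a(m)2^{-sa}$, with integers $0\le\phi_a(m)\le2^s$ depending only on $m\bmod2^s$. Put
$$
\alpha=-4\rho\,\phi_a(m)j_m,\qquad\alpha'=4\rho\,\phi_a(m+1)j_m.
$$
Take $M_0=\alpha+\alpha'$ and $M_1=(\alpha'(D-t_0)-\alpha t_0)/(2\rho)$. These are even integers. They lie in the above range, because $|\alpha|,|\alpha'|\le4\rho2^sB\le r_0/16$ for large $s$.

With this choice, $\mu_T|_{I_m}$ has the same mass and first moment as
$$
8\rho F_T(\xi)j_m\big(\phi(m+1)\delta_{D(m+1)}-\phi(m)\delta_{Dm}\big).
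$$
Replacing one measure by the other changes a second primitive only inside $I_m$. After all these replacements, the mass at $Dm$ is
$$
8\rho F_T(\xi)\phi(m)(j_{m-1}-j_m)=-8\rho F_T(\xi)\phi(m)\sgn y^w_m.
$$
Now (2) follows from~\eqref{equ:ruler}, and (1) holds by construction.
\end{proof}

\subsection{Definition of the Tower}\label{sec:deftower}
The tower has $K$ \textbf{blocks}, numbered $i=0,\ldots,K-1$. Block $i$ holds counters $x_i\in(\Z/B)^\rho$. It also holds two pieces of data that never change: a unit $\zeta_i\in(\Z/P)^\times$ and a function $o_i:\Z/\rho\to\Z/B$.

An edge of $\mathcal N_K$ consists of a time $t\in\Z/P^K$ and a state of all the blocks. It has length one, and leads from time $t-1$ to time $t$.

Block $i$ is \textbf{awake} at time $t$ if $P^i\mid t$. Its \textbf{local time} is then $t/P^i$, and its \textbf{phase} is $u_i=\zeta_i^{-1}t/P^i\in\Z/P$. It selects its counter of index $u_i\bmod\rho$. Its \textbf{corrected counters} are $\bar x_{i,a}=x_{i,a}-o_i(u_i-a)$. Every awake block other than the last one has phase zero.

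Let $i$ be the last awake block at time $t$. The particle obeys the following rules.
\begin{itemize}
\item The threshold is $-\tau_i\psi(u_i,\bar x_i)$.
\item The sign with which the particle passes is added to the selected counter of every awake block.
\item If block $i$ selects a counter $a\in\{1,\ldots,d\}$, the particle receives the kick $\epsilon_i2^{-sa}\Re(\ii^{x_{i,a}})$ twice, once before and once after the counter changes.
\end{itemize}
The scales have the form
\begin{equation}\label{equ:scales}
\tau_i=2^{g_0-g_1i},\qquad\epsilon_i=2^{-\lfloor g_2i\rfloor},
\end{equation}
with positive integers $g_0,g_1$ independent of $K$ and a bounded positive $g_2\in K^{-1}\Z$, to be chosen below.

The map $\sigma_-^{-1}\sigma_+$ adds $2$ to every selected counter. Hence every vertex is closed of degree $B/2=b-1$, and the threshold is constant on it. After absorbing the thresholds and the two kicks into the edges, each $h_e$ and each $\kappa_e$ is a sum of at most three terms of the form $\pm\tau_i$ or $\pm\epsilon_i2^{-sa}$.

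\subsection{Noise}
Let $\varpi$ be a period of the powers of $P$ modulo the odd number $\prod_{w\in\mathcal W}\ell(w)$, and let $K$ be a multiple of $\varpi|\mathcal W|$. Divide $\{0,\ldots,K-1\}$ into consecutive windows of length $\varpi|\mathcal W|$. A sequence $(w_0,\ldots,w_{K-1})\in\mathcal W^K$ is \textbf{balanced} if the pair $(w_i,\ i\bmod\varpi)$ takes every value once in each window. The number of balanced sequences is
$$
(|\mathcal W|!)^{K/|\mathcal W|}\ge(|\mathcal W|/3)^K.
$$

Fix a balanced sequence, and put $\ell^{(i)}=\ell(w_0)\cdots\ell(w_{i-1})$. The \textbf{noise} of block $i$ is the function
$$
\mathsf n_i(t)=\sum_{j<i,\ \ell^{(j)}\mid t}\sgn y^{w_j}\big(2^{s+1}P^{i-j-1}t/\ell^{(j)}\big).
$$
It will be the sign imposed by the earlier blocks at local time $t$. By Lemma~\ref{lem:ruler}, at most one term is nonzero. The function $\mathsf n_i$ is odd and $\ell^{(i)}$-periodic, and vanishes exactly on $\ell^{(i)}\Z$. Put
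$$
J_i(t)=\sum_{0<t'\le t}\mathsf n_i(\rho t'),\qquad
T_i=\sum_{t=0}^{\ell^{(i)}-1}\ii^{J_i(t)},\qquad
\Pi_i=\sum_{t=0}^{\ell^{(i)}-1}\ii^{J_i(t)}(\delta_{\rho t}+\delta_{\rho(t+1)}).
$$
Oddness gives $J_i(\ell^{(i)}-1)=0$.

\begin{lemma}\label{lem:noise}
There is $\Omega\ge1$, independent of $K$ and of the balanced sequence, such that:
\begin{enumerate}
\item $C^{-1}\Omega^i\le P^i\ell^{(i)}|T_i|\le C\Omega^i$.
\item $\Pi_i-T_i(\delta_0+\delta_{\rho\ell^{(i)}})=\Phi_i''$, where $\Phi_i$ is continuous, supported in $[0,\rho\ell^{(i)}]$, and bounded by $C\ell^{(i)}|T_i|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j<i$, put $J_{ij}(r)=\sum_{0<r'\le r}\sgn y^{w_j}(2^{s+1}P^{i-j-1}\rho r')$. The summand is odd and $\ell(w_j)$-periodic. Hence $J_{ij}$ is $\ell(w_j)$-periodic, and $J_{ij}(\ell(w_j)-1-r)=J_{ij}(r)$. If $t=\sum_jr_j\ell^{(j)}$ with $0\le r_j<\ell(w_j)$, then $J_i(t)=\sum_jJ_{ij}(r_j)$. Therefore
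$$
\Pi_i=(\delta_0+\delta_\rho)*\pi_0*\cdots*\pi_{i-1},\qquad\pi_j=\sum_{r=0}^{\ell(w_j)-1}\ii^{J_{ij}(r)}\delta_{\rho\ell^{(j)}r}.
$$

So $T_i$ is the product of the masses of the $\pi_j$. Each mass is a sum of an odd number of powers of $\ii$. It is thus a nonzero Gaussian integer, of modulus between $1$ and $\ell_{\max}$. It depends only on $w_j$ and on $i-j$ modulo $\varpi$. Consequently, every complete window contributes the same factor to $P^i\ell^{(i)}|T_i|$, whatever $i$ is. This proves~(1).

Let $\Pi^j$ be the partial convolution ending with $\pi_{j-1}$. It is symmetric on $[0,\rho\ell^{(j)}]$, and has mass $2T^j$ with $|T^j|\le|T_i|$. Hence $\Pi^j-T^j(\delta_0+\delta_{\rho\ell^{(j)}})$ has zero mass and zero first moment. It is the second derivative of a function $\Phi^j$ supported in that interval, and $\Phi^0=0$.

The translates that make up $\Phi^j*\pi_j$ have supports with disjoint interiors. The second derivative of $\Phi^{j+1}-\Phi^j*\pi_j$ has total variation at most $4\ell_{\max}|T_i|$. So
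$$
\|\Phi^{j+1}\|_\infty\le\|\Phi^j\|_\infty+4\ell_{\max}|T_i|\rho\ell^{(j+1)}.
$$
Since $\ell^{(j+1)}\ge3\ell^{(j)}$, summing over $j<i$ gives~(2).
\end{proof}

\subsection{Proof of Theorem~\ref{thm:tower}}
We attach a connection to each balanced sequence. Choose $\xi_i$, as a function of $T_i$, with $F_{T_i}(\xi_i)\ge|T_i|/2$. Set
$$
\zeta_i=\ell^{(i)},\qquad o_i(r)=J_i(\lfloor\ell^{(i)}r/\rho\rfloor)\quad(0\le r<\rho).
$$
Let the corrected counters of block $i$ be $(0,\xi_i,\ldots,\xi_i,0)$ just after time zero.

\smallskip
\noindent\underline{Expected behavior}:
We say that block $i$ \textbf{behaves as expected} if two conditions hold. At local times $t\notin\ell^{(i)}\Z$, it receives the sign $\mathsf n_i(t)$. The signs that it receives at the local times $\ell^{(i)}u$ form a run as in Lemma~\ref{lem:schedule}, for $w_i$ and $\xi_i$.

Assume this. Counter $a$ is selected at the local times congruent to $\ell^{(i)}a$ modulo $\rho$. Between two of its steps in the run, it takes the values $x+J_i(t)$ for $0\le t<\ell^{(i)}$, where $x$ is its value in the run. In particular, it returns to $x$. By the choice of $o_i$, the corrected counters at local time $\ell^{(i)}u$ are those of the run, and the phase is $u$.

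We now measure the kicks of block $i$ in local time and in units of $\epsilon_i$. By Lemma~\ref{lem:noise}, they form the measure $\mu_{T_i}$, with time dilated by $\ell^{(i)}$, plus the second derivative of
$$
\sum_{a=1}^d2^{-sa}\sum_{u>-\rho,\ u\equiv a\bmod\rho}\Re\big(\ii^{x_a(u)}\Phi_i(\,\cdot-\ell^{(i)}u)\big).
$$
Here $x_a(u)$ is the value in the run, and is $\xi_i$ for $u<0$. This function is bounded by $C\ell^{(i)}|T_i|$. By Lemma~\ref{lem:schedule}(1), it takes the same value at all the local times $\ell^{(i)}Dm$.

Hence the expected kicks of block $i$ do not depend on the later blocks. In global time, they are the second derivative of a function $Y_i$ such that
\begin{equation}\label{equ:Yi}
Y_i(P^i\ell^{(i)}Dm)=8\rho D\,\epsilon_iP^i\ell^{(i)}F_{T_i}(\xi_i)\,y^{w_i}_m,\qquad|Y_i|\le C\epsilon_iP^i\ell^{(i)}|T_i|.
\end{equation}

\smallskip
\noindent\underline{Choice of scales}:
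Take $g_2$ within $1/K$ of $g_1+\log_2\Omega$. By Lemma~\ref{lem:noise}, there is $C_1$, independent of $g_1$ and $K$, with three properties.
\begin{itemize}
\item We have $|Y_i|\le C_12^{-g_1i}$.
\item Every nonzero value $Y_i(P^i\ell^{(i)}Dm)$ has modulus at least $C_1^{-1}2^{-g_1i}$.
\item For given $w_0,\ldots,w_{i-1}$, distinct choices of $w_i$ give values $Y_i(P^i\ell^{(i)}D)$ that differ by at least $C_1^{-1}2^{-g_1i}$.
\end{itemize}
Choose $g_0$ with $2^{g_0}>2C_1$, and then $g_1$ with $(4C_1+2^{g_0})2^{-g_1}<C_1^{-1}$.

\smallskip
\noindent\underline{Verification}:
Start the particle along $Y=\sum_iY_i$. We show by induction that all the blocks behave as expected, so that the particle follows $Y$, until time $P^K\ell^{(K)}$.

Consider an earlier time $P^it>0$, where $i$ is the last awake block. Let $j\le i$ be maximal with $\ell^{(j)}\mid t$. By~\eqref{equ:Yi}, the functions $Y_0,\ldots,Y_{j-1}$ vanish at this time.

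If $j<i$, then $Y_j$ is nonzero, and dominates the later $Y_{j'}$ together with the threshold. The particle passes with the sign of $Y_j$, which is the noise of the blocks $j+1,\ldots,i$. The blocks $0,\ldots,j$ are at a step of phase zero in their runs, where either sign is allowed.

If $j=i$, every awake block is at a step of its run, and only block $i$ imposes a condition. If $\psi\ne0$, the threshold dominates $Y$ and forces the sign $\psi$. If $\psi=0$, the step is $Dm$, where either $2^s\nmid m$, or $i=K-1$ and $2^{s+1}\mid m$. In both cases $y^{w_i}_m\ne0$, since the final time has not been reached. So the sign is $\sgn y_m^{w_i}$. This completes the induction.

At time $P^K\ell^{(K)}$, the threshold and all the $Y_i$ vanish. We have obtained a connection of length at most $(P\ell_{\max})^K$. If two balanced sequences first differ at index $i$, their heights differ at time $P^i\ell^{(i)}D$. So the connections are distinct.
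\qed

\section{Simulation on a Fixed Diagram}\label{sec:machine}

The goal of this section is the following theorem.

\begin{theorem}\label{thm:network}
There exist $c>0$, a prime $b\ge5$, a $b$-admissible diagram $\Gamma$, and a dense set of $\ell\in\R_{>0}^E$ such that
$$
\limsup_{R\to\infty}\frac{N(\Gamma,\ell,R)}{R^{2+c}}=\infty.
$$
\end{theorem}

\noindent\textit{\textbf{Convention.}} A constant is \textbf{absolute} if it is independent of $\mathcal B$, $s$, $\mathcal W$ and $K$. We always assume that $K$ is large in terms of the other data.

\subsection{Arithmetic Description of the Towers}
We use formulas whose variables range over the integers in $[0,M)$. They are built from the relations $x+y=z$, $xy=z$ and $x=\text{constant}$, by negations, finite disjunctions and existential quantifiers. The \textbf{depth} of a formula is the depth of nesting of these operations. A disjunction of any size counts once.

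\begin{lemma}[{\cite[Section~V.3]{HP}}]\label{lem:exp}
The relation $z=x^y$ is defined by a first-order formula in addition and multiplication whose quantifiers are bounded by polynomials in $x,y,z$.
\end{lemma}

An edge of $\mathcal N_K$ is a word of $K$ letters. The $i$-th letter records the $i$-th digit of the time in base $P$, and the state of block $i$. For large $s$, there are at most $P^2B^{2\rho}\le2^{7s}$ letters. We regard the edge as an integer written in base $2^{7s}$.

Define the \textbf{head code} of $e$ to be the pair $(\mathsf v,\mathsf c)$ obtained as follows. The element $\mathsf c\in\Z/(b-1)$ is the integer part of half the counter selected by block $0$. The edge $\mathsf v$ is obtained from $e$ by subtracting $2\mathsf c$ from every selected counter. The \textbf{tail code} of $e$ is the head code of $\sigma_-^{-1}e$. Each code determines $e$. The negative and positive links join the head $(\mathsf v,\mathsf c)$ to the tails $(\mathsf v,\mathsf c)$ and $(\mathsf v,\mathsf c+1)$, respectively.

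\begin{lemma}\label{lem:definable}
There is an absolute integer $A_0$ such that the following holds with $M=2^{A_0sK}$. One can write
$$
h_e=\sum_jf_j(e)\upsilon_j,\qquad\kappa_e=\sum_jf'_j(e)\upsilon_j,
$$
with real numbers $\upsilon_j$, integers $0\le f_j(e),f_j'(e)\le2^K$, and a number of terms independent of $K$. The graphs of $f_j$, of $f_j'$ and of the two codes are defined by formulas of depth at most $A_0$, which depend on $K$ only through their constants.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:exp}, one fixed formula, with the base as a constant, extracts the $i$-th letter of a word. Any condition on an absolutely bounded number of letters is a finite table, hence has absolutely bounded depth. The same then holds for the statements that the time digits before position $i$ are all $0$, or all $P-1$.

The map $\sigma_-$ and the head code act letter by letter, through finite tables whose inputs are the $i$-th letter, the $0$-th letter and these two statements. This defines the two codes.

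Each of $h_e$ and $\kappa_e$ is a sum of at most three terms, each equal to $0$ or $\pm2^{-m}$. By~\eqref{equ:scales}, the sign and the exponent $m$ are computed from the index and the letter of the last awake block at one end of $e$. This uses a finite table and an absolutely bounded number of arithmetic operations. Moreover $-g_0\le m\le CK$. Write $2^{-m}=2^{rK-m}2^{-rK}$ with $r=\lceil m/K\rceil$. We take one index $j$ for each term, each sign and each value of $r$, with $\upsilon_j=\pm2^{-rK}$.
\end{proof}

\subsection{Reversible Programs}
A program acts on registers with integer values in $[0,8M^2)$. An \textbf{instruction} has the form ``if $x_i\ge m$, add $m'$ to $x_j$'', where $i\ne j$ and $m,m'$ are integer constants. \textbf{Programs} are built from instructions by concatenation and by loops ``for $u=0,\ldots,M-1$''. The register $u$ of a loop is zero outside the loop, and is restored by its body. The number of instructions executed does not depend on the input.

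\begin{lemma}\label{lem:program}
For a formula of depth $r$, there are programs that add its truth value to a separate register, or subtract it, and restore all the other registers. They use $O(r+1)$ auxiliary registers, initially zero, and execute at most $CM^{O(r+1)}$ instructions. The implied constants are absolute, and $C$ and the form of the programs depend only on the form of the formula. The same holds for adding or subtracting the value of a function defined by such a formula.
\end{lemma}

\begin{proof}
We always perform additions before subtractions, so that the registers stay nonnegative. For $x<M$, consider the program
\begin{equation}\label{equ:repeat}
\text{repeat $M$ times: \{add $1$ to $x$; if $x>M$, act\}; then subtract $M$ from $x$.}
\end{equation}
It performs the action in the last $x$ iterations, and restores $x$. So we can add $\pm x$ to another register, and in particular we can copy $x$ and later erase the copy. We add $\pm xy$ by nesting two such programs, the two conditions being summed in an auxiliary register.

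To test $xy=z$, add $M+xy-z$ to an auxiliary register. Two instructions then add the truth value of ``this register equals $M$'' to the output. Finally, undo the first step. The other basic relations are similar.

A negation is handled by adding one and subtracting a truth value. For a disjunction or an existential quantifier, sum the relevant truth values in one auxiliary register, test whether the sum is positive, and subtract them again. All the terms use the same auxiliary registers. The bounds follow by induction.

Finally, $f(x)$ is the sum over $u<M$ of the truth values of $u<f(x)$.
\end{proof}

\subsection{Programs as Networks}
In this subsection, all the edges have length one. Shifts and kicks are zero unless stated otherwise. We join consecutive edges of a path by a single positive link with threshold $-1$.

An \textbf{ascending loop} with parameter $H$ has two open vertices and three edges. The first vertex has threshold $\frac12$. It receives the entering edge through a negative link and the \emph{return edge} through a positive link. Both links lead to the \emph{forward edge}, which has shift $1$. The forward edge ends at the second vertex, which has threshold $H-\frac12$. There the negative link leads to the return edge, and the positive link leads to the \emph{exit edge}, which has shift $-H$.

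A \textbf{descending loop} is obtained by reversing all the signs. A \textbf{wire} $W_H$ is an ascending loop followed by a descending loop, both with parameter $H$.

\begin{lemma}\label{lem:wire}
Suppose that a particle enters $W_H$ with height $y$ and slope $v\ge0$. Assume that $|y|$, $|2Hv-j|$ and $(2j+2)v$ are at most $\frac1{20}$, for an integer $0\le j<H$. Then the particle leaves after time exactly $4H$, with height $y+4Hv-2j$.
\end{lemma}

\begin{proof}
After the $t$-th passage of the ascending forward edge, the height is $y+t+(2t-1)v$. It first exceeds $H-\frac12$ for $t=H-j$, when it is within $\frac3{20}$ of $H$. So the particle reaches the descending loop after time $2(H-j)$, with height $y+(2Hv-j)-2jv$. In the same way, it passes the descending forward edge $H+j$ times. The total time is $4H$ and the total shift is $-2j$.
\end{proof}

Let $\Lambda=8000M^2$. We encode the values $x=(x_1,\ldots,x_r)$ of the registers by a particle of height zero and slope
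$$
v(x)=\sum_{i=1}^rx_i\Lambda^{-r-i}\le\frac{\Lambda^{-r}}{1000}.
$$
Put $H_0=\Lambda^{2r}$. Then $H_0v$ is an integer and $H_0v^2\le10^{-6}$. In particular, Lemma~\ref{lem:wire} applies to all the wires below. We define three \textbf{modules}.
\begin{itemize}
\item A \textbf{plain module} is a path of four edges followed by $W_{H_0-1}$. A kick on its last edge adds any prescribed constant to a register.
\item A \textbf{split} for the condition $x_i\ge m$ starts with $W_{H_1}$, where $H_1=\Lambda^{r+i-1}$. This wire produces the height $4(x_i+\theta)/\Lambda$, with $0\le\theta\le\frac1{1000}$. A vertex with threshold $4(m-\frac12)/\Lambda$ then sends the particle to one of two branches, according to the condition. Each branch is a path of four edges followed by $W_{H_0-H_1-1}$.
\item A \textbf{merge} has two entrances, used when $x_i\ge m$ and when $x_i<m$. Each starts with $W_{H_1}$. They meet at a vertex with the same threshold, through a positive and a negative link respectively. They continue with four edges and $W_{H_0-H_1-1}$.
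\end{itemize}
Every module takes time exactly $4H_0$. The final height is $4H_0v$ minus an integer, and has modulus less than one. Hence it is zero.

An instruction consists of a split, two plain modules and a merge. A loop consists of a merge for $u\ge1$, the body, the increment of $u$, a split for $u\ge M$, and the subtraction of $M$ on exit. Thus every program is executed by a network with open vertices, in a time that does not depend on the input. Its diagram depends only on the form of the program.

\begin{lemma}\label{lem:simulation}
There is an absolute constant $A$ with the following property. Given $\mathcal B$, $s$ and $\mathcal W$, there is a diagram $\Gamma_0$ with exactly one closed vertex, of degree $b-1$. For every large $K$ as in Theorem~\ref{thm:tower}, some network on $\Gamma_0$ with unit lengths has at least $(|\mathcal W|/3)^K$ connections of length at most $C(2^{As}P\ell_{\max})^K$.
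\end{lemma}

\begin{proof}
Take a closed vertex with threshold zero, whose heads and tails are indexed by $\Z/(b-1)$. Link the head $\mathsf c$ negatively to the tail $\mathsf c$, and positively to the tail $\mathsf c+1$. At this vertex, one register holds $\mathsf v$ and all the others are zero.

From the tail $\mathsf c$, a plain module adds $\mathsf c$ to a second register. We merge the $b-1$ branches according to this register. By Lemmas~\ref{lem:definable} and~\ref{lem:program}, a program then does the following.
\begin{enumerate}
\item It computes the edge $e$ with tail code $(\mathsf v,\mathsf c)$, and erases this code by subtracting it as a function of $e$.
\item It emits the signals described below.
\item It computes the head code $(\mathsf v',\mathsf c')$ of $e$, and erases $e$.
\end{enumerate}
We split according to $\mathsf c'$, subtract $\mathsf c'$, and lead the branch to the head $\mathsf c'$. After padding the branches with plain modules, the total time $\Theta$ is independent of $e$. The number of registers is absolutely bounded, so $\Theta\le C2^{AsK}$ with $A$ absolute.

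A \textbf{signal} is a shift or kick proportional to a small parameter $\delta>0$, placed on the last edge of the acting module in~\eqref{equ:repeat}. For each $j$, we compute $x=f_j'(e)$, emit the kick $\delta\upsilon_j$ exactly $x$ times, and erase $x$. The kicks occur at times $t_1,t_1-t_2,\ldots,t_1-(x-1)t_2$, where $t_1$ and $t_2$ do not depend on $e$. They change the final height by
$$
\delta\upsilon_j\Big(x(\Theta-t_1)+\binom x2t_2\Big).
$$
We cancel this change by emitting one constant shift $x$ times and another $\binom x2$ times. We also emit the shift $\delta\Theta\upsilon_j$ exactly $f_j(e)$ times.

Write $v(\mathsf v)$ for the slope that encodes $\mathsf v$. Suppose that a particle leaves the tail $\mathsf c$ with height and slope $(\delta\Theta y,\ v(\mathsf v)+\delta v)$. For bounded $(y,v)$ and small $\delta$, it follows the program. It arrives at the head $\mathsf c'$ with
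$$
\big(\delta\Theta(y+v+h_e),\ v(\mathsf v')+\delta(v+\kappa_e)\big).
$$
Hence, for small $\delta$, the finitely many connections of Theorem~\ref{thm:tower} give distinct connections of the new network. Their lengths are multiplied by $\Theta$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:network}}
By Lemma~\ref{lem:bridges}, choose $\mathcal B$ so that the sum of $\ell^{-2}$ over $\mathcal B$ is at least $2^{2A+7}$. Then
$$
\sum_{w\in\mathcal B^s}\ell(w)^{-2}\ge2^{(2A+7)s}.
$$
Sort the words by the dyadic range of $\ell(w)$. One class $\mathcal W$ satisfies
$$
|\mathcal W|\ge\frac{2^{(2A+7)s}\ell_{\max}^2}{4(s\log_2V+1)}.
$$
On the other hand, $(2^{As}P\ell_{\max})^2=4\cdot2^{(2A+6)s}\ell_{\max}^2$. We can therefore fix a large $s$, and then $c>0$, such that
\begin{equation}\label{equ:gain}
|\mathcal W|/3>(2^{As}P\ell_{\max})^{2+c}.
\end{equation}

Obtain $\Gamma$ from $\Gamma_0$ by replacing each edge with an edge followed by two ascending loops. No cycle of positive links passes through an edge that enters a loop, and no cycle of negative links passes through a return edge. Every sequence of links of one sign reaches such an edge, unless it stops earlier. So $\Gamma$ is $b$-admissible.

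Consider length vectors $\ell$ for which there is an integer $q$ with the following property: $q\ell$ is integral, and the two loops in each replacement have coprime lengths after multiplication by $q$. Such vectors are dense.

For such an $\ell$, we can choose the parameters of the loops so that a particle of height and slope zero crosses every replacement in the same time $\Theta'$. Given a network on $\Gamma_0$ with unit lengths, add the shift $\delta\Theta'h_e$ and the kick $\delta\kappa_e$ to the last edge of the replacement of $e$. As in Lemma~\ref{lem:simulation}, any finite set of connections is reproduced for small $\delta$, with lengths multiplied by $\Theta'$. Since $\Theta'$ is independent of $K$, the theorem follows from Lemma~\ref{lem:simulation} and~\eqref{equ:gain}.
\qed

\section{Density of Free Realizations}\label{sec:planting}

The goal of this section is the following theorem.

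\begin{theorem}\label{thm:planting}
Let $b\ge5$ be prime, let $\Gamma$ be a $b$-admissible diagram with $N$ edges, and let $n\ge4N+6$. Let $\mathcal F$ be $\mathcal X_n$ or $\mathcal P_n$. Then the spheres that have a free realization of $\Gamma$ are dense in $\mathcal F$.
\end{theorem}

\subsection{Holonomy Covers}
Let $q$ be a large power of $b$. Consider the spheres $X\in\mathcal F$ for which $qk_2,\ldots,qk_n$ are integers prime to $b$. As $q$ varies, they are dense in $\mathcal F$.

The metric of such a sphere is $|u\,dz|$, where $u$ is a constant multiple of $\prod_i(z-x_i)^{-k_i}$. The form $\omega=u\,dz$ is single valued on a cyclic cover $Y$ of degree $q$. It has $q/b$ zeros of order $b-2$ over $x_1$. Over each other $x_i$, it has one \textbf{large zero}, of order $q(1-k_i)-1$. Its stratum $\mathcal H$ is connected by~\cite{KZ}, since there are more than two zeros and $b-2$ is odd.

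Let $H^1_a\subset H^1(Y;\C)$ be the eigenspace on which the deck group acts as it does on $u^a$. Its dimension is at most $n-2$, with equality when $a$ is prime to $b$. The corresponding eigenspace of $H^1(Y,Z;\C)$ for $a=1$ maps isomorphically to $H^1_1$, and we identify the two. Note that
\begin{equation}\label{equ:noreal}
H^1_1\cap\overline{H^1_1}=0.
\end{equation}

The nearby spheres with the same curvatures have periods that fill an open subset of $H^1_1$. For polygons with one side normalized to be horizontal, the periods fill an open subset of a real form $L$ of $H^1_1$, parameterized by the lengths of the sides. It has a basis whose periods are algebraic integers. If $\mathcal F=\mathcal X_n$, let $L$ be any real form of $H^1_1$ with such a basis. In both cases, small deformations $\omega+w$ with $w\in L$ come from spheres in $\mathcal F$.

\begin{lemma}\label{lem:dense}
For a dense set of $X\in\mathcal F$ with the given curvatures, the orbit of $Y$ is dense in $\mathcal H$.
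\end{lemma}

\begin{proof}
We follow~\cite{MW}. There are countably many orbit closures. So for generic $X$, a branch of the orbit closure $\mathcal M$ contains all the nearby members of the family. Hence $p(T\mathcal M)\supset H^1_1$. Every $H^1_a$ with $a$ prime to $b$ therefore lies in exactly one Galois conjugate of $p(T\mathcal M)$. The units $a$ with $H^1_a\subset p(T\mathcal M)$ form a subgroup $\mathcal A\subset(\Z/q)^\times$, which contains $-1$.

The derivative of the period matrix along the Teichm\"uller disc is, up to a constant, the pairing $\int_Y\alpha\beta\,\bar\omega/\omega$ of holomorphic forms. By Lemma~\ref{lem:orbitclosures}(2), it vanishes when $\alpha$ and $\beta$ lie in different conjugates. For odd $1\le a\le b-4$, put
$$
f=\prod_{i\le2a+2}(z-x_i),\qquad\alpha=u^{a+2}f\,dz,\qquad\beta=u^{-a}f^{-1}dz.
$$
By~\eqref{equ:family}, both forms are square integrable, hence holomorphic on $Y$. Since $\alpha\beta=\omega^2$, their pairing is nonzero. Thus $a\in\mathcal A$ implies $a+2\in\mathcal A$.

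So $\mathcal A$ contains $\pm1,\pm3,\ldots,\pm(b-2)$, which represent all the units modulo $b$. It also contains $3(b-2)$, which is a further residue modulo $b^2$. Hence $\mathcal A$ maps onto $(\Z/b^2)^\times$, and so $\mathcal A=(\Z/q)^\times$. This gives
$$
\dim p(T\mathcal M)\ge\tfrac45q(n-2)\ge\tfrac85g\ge g+2.
$$
On a holonomy double cover, the zeros of each odd order come in pairs. Since $q/b$ is odd, Lemma~\ref{lem:orbitclosures}(3) gives $\mathcal M=\mathcal H$.
\end{proof}

From now on, we fix such an $X$, and rescale $Y$ to have area one. It suffices to approximate $X$ by spheres with free realizations.

\subsection{A Model Surface}
\begin{lemma}\label{lem:model}
Some $Y_0\in\mathcal H$ has vertical saddle connections $(\gamma_e)_{e\in E}$ that meet as prescribed by the links of $\Gamma$, with the closed vertex at a zero of order $b-2$. Their classes in $H_1(Y_0,Z)$ are linearly independent.
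\end{lemma}

\begin{proof}
Since $\sigma_+$ and $\sigma_-$ have no cycles, they extend to cyclic permutations of $E$. Take a horizontal cylinder of circumference $N$. Label the unit segments of its bottom in the order $\sigma_+$ and those of its top in the order $\sigma_-$, and glue equal labels. The closed vertex of $\Gamma$ becomes a zero of order $b-2$. There are between $1$ and $N$ other vertices. Each has an adjacent half-disc that corresponds to no link of $\Gamma$.

At such a vertex, of order $m$, cut a short slit into this half-disc. Take a second translation surface with a saddle connection of the same holonomy, joining distinct zeros of orders $m'$ and $m''$. Cut it there, and glue the two slits crosswise. The vertex acquires order $m+m'+1$, and the other end of the slit acquires order $m''+1$. The remaining zeros, and the links of $\Gamma$, are unchanged. The second surface can have any list of positive orders with even sum that includes $m'$ and $m''$, by breaking up a zero~\cite{KZ}.

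Perform this operation once at each of these vertices. Choose $m'$ and $m''$ so as to produce two of the large zeros of $\mathcal H$. When parity requires it, include one zero of order $b-2$ in the second surface. In the last operation, include all the remaining zeros of $\mathcal H$; the parity is then automatic. This is possible because $n>2N$ and $q$ is large.

The complement of the $\gamma_e$ is connected. So each $\gamma_e$ is crossed once by a closed curve that avoids the others, which proves independence. Finally, rotate the surface by $\pi/2$.
\end{proof}

We take $Y_0$ of area one.

\subsection{A Criterion for Freeness}
Let $\mathcal G$ be the graph whose nodes are the edges of $\Gamma$ and whose arcs are the links. Map it to $Y_0\setminus Z$, sending each node to the midpoint of its saddle connection, and each link around the zero on its side. Since the $\gamma_e$ are independent, the kernel of $H_1(\mathcal G)\to H_1(Y_0)$ is generated by the loop around the closed vertex. Complete this loop to a basis by cycles $c_1,\ldots,c_r$, where $r\le N$.

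Let $W\subset H^1(Y\setminus Z;\R)$ be the pullback of the space of classes on the punctured sphere that vanish on the loop around $x_1$. It is rational of dimension $n-2$. It is the space of variations of the rotational holonomy in $\mathcal F$.

A path from $Y_0$ to $Y$ transports the classes $\gamma_e$ and $c_j$ to $Y$. Consider the following conditions on this path.
\begin{itemize}
\item[(F1)] Evaluation on the $\gamma_e$ maps $L$ onto $\C^E$.
\item[(F2)] Evaluation on the $c_j$ maps $W$ onto $\R^r$.
\end{itemize}
A realization whose lift has these classes is free if both conditions hold. Indeed, the bends form a $1$-cochain on $\mathcal G$, whose sum along a cycle is the variation of its holonomy, up to sign. By (F2), varying the curvatures produces every cohomology class allowed by~\eqref{equ:closed}. By (F1), at fixed curvatures we can vary all the lengths and directions independently, and the directions produce every coboundary.

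\begin{lemma}\label{lem:linear}
Each of \textup{(F1)} and \textup{(F2)} holds after moving the transported classes by a suitable element of $\mathbf G$. Moreover, let $U\subset H^1(Y,Z;\R)$ satisfy $\dim p(U)\ge2N$. After moving the $\gamma_e$ by a suitable element of $\mathbf G$, evaluation maps $U$ onto $\R^E$.
\end{lemma}

\begin{proof}
Choose a basis of the span of the $\gamma_e$ in which the first vectors are absolute and the others have independent boundaries. By Witt's theorem, $\mathbf G$ moves the absolute vectors to any independent tuple with the same intersection numbers. The other vectors can then be changed by arbitrary absolute classes. So the images can be chosen one at a time, each in a translate of a subspace of codimension less than $N$ in $H_1(Y;\R)$. Their independence will follow from the choices below.

For the last assertion, the restriction of the next vector to $U$ ranges over an affine space of dimension greater than $N$. It can therefore avoid the span of its predecessors.

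For (F1), the map $H_1(Y;\R)\to\operatorname{Hom}_\R(L,\C)$ is onto by~\eqref{equ:noreal}. The real and imaginary parts of the next functional must be independent modulo those of its predecessors. This fails on an algebraic set of codimension at least $(n-2)-2(N-1)-1\ge N$, which can be avoided.

For (F2), the $c_j$ can be moved to any tuple in $H_1(Y\setminus Z;\R)$ that has the same intersection numbers and is independent in $H_1(Y;\R)$. Each ranges over an affine subspace of codimension less than $N$. It must be independent of its predecessors both in $H_1(Y;\R)$ and in $W^*$. This excludes two subspaces of codimension at least $n-2-N\ge N$.
\end{proof}

The group $\mathbf G$ is connected and the monodromy is Zariski dense in it. So some path satisfies both (F1) and (F2). These conditions are witnessed by two nonzero determinants, which are polynomials in the transported integral classes with algebraic integer coefficients. Choose an integer $N_0\ge3$ that divides neither determinant.

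Let $\widehat{\mathcal H}$ be a connected finite cover of the area-one locus on which the zeros are labeled and $H_1(Y,Z;\Z/N_0)$ is trivialized. By duality, $H_1(Y\setminus Z;\Z/N_0)$ is trivialized too. Lift the chosen path, and keep the names $Y_0$ and $Y$ for its endpoints. The determinants are now constant modulo $N_0$. Therefore
\begin{equation}\label{equ:everypath}
\text{(F1) and (F2) hold for every path from $Y_0$ to $Y$ in $\widehat{\mathcal H}$.}
\end{equation}
Let $\nu$ be the Masur--Veech probability measure on $\widehat{\mathcal H}$. It is ergodic for $a_t$, since the cover is connected.

\subsection{Limits of Tangent Spaces}
Put $m=2N$ and $\mathbf V=p^{-1}(H^1_\perp)$. The derivative of the $SL(2,\R)$-action preserves the bundle $\mathbf V\otimes\C=\mathbf V\otimes\R^2$. It acts by the Kontsevich--Zorich cocycle on the first factor, and linearly on the second.

Since $\dim L\ge2m+4$, there is an $m$-dimensional subspace $L_0\subset L\cap(\mathbf V\otimes\C)$ whose real parts span an isotropic subspace. For $\nu$-almost every $Y'$, let $U(Y')\subset\mathbf V$ be the sum of the Oseledets lines with exponents $\lambda_2,\ldots,\lambda_{m+1}$. We regard it as a space of real vectors in $\mathbf V\otimes\C$.

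\begin{lemma}\label{lem:limit}
For $\nu$-almost every $Y'$, the pair $(Y',U(Y'))$ lies in the closure of the set $\{a_tr_\theta(Y,L_0)\mid t\ge0,\ \theta\in\R\}$.
\end{lemma}

\begin{proof}
The bundle $\bigwedge^m(\mathbf V\otimes\R^2)$ has the simple top exponent
$$
\chi=m+\lambda_2+\cdots+\lambda_{m+1},
$$
with Oseledets line $\bigwedge^mU$. It has the equivariant quotient
$$
\mathbf H=\big({\textstyle\bigwedge^m}H^1_\perp\big)_{\mathrm{prim}}\otimes\operatorname{Sym}^m\R^2,
$$
which has the same top exponent because $U$ is isotropic. We use the norms induced by Lemma~\ref{lem:cocycle}(3), and the quotient norm on $\mathbf H$.

The factor $\R^2$ is isomorphic to the tautological bundle, and the identity component of the algebraic hull does not change in a finite cover. So $\mathbf H$ is irreducible by Lemma~\ref{lem:cocycle}(1). Let $\xi$ span $\bigwedge^mL_0$. Its image $\bar\xi\in\mathbf H$ is nonzero, because the real parts of a basis of $L_0$ are isotropic, and are independent in $H^1_\perp$ by~\eqref{equ:noreal}.

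Average $a_tr_\theta(Y,L_0,[\bar\xi])$ over $[0,T]\times[0,2\pi]$, and take a limit $\hat\nu$ along a sequence $T\to\infty$. As for all such averages, $\hat\nu$ is invariant under the upper triangular group. By Lemma~\ref{lem:orbitclosures}(1), it is a probability measure whose projection to $\widehat{\mathcal H}$ is absolutely continuous. By ergodicity, this projection is $\nu$. By Lemma~\ref{lem:bew}, the last component lies almost surely in the top Lyapunov line of $\mathbf H$.

The logarithmic expansion of a line under $a_1$ is a bounded continuous function. Integrating it and telescoping, we obtain
$$
\frac1{2\pi T}\int_0^{2\pi}\log\|a_Tr_\theta\bar\xi\|\,d\theta\longrightarrow\chi
$$
along the sequence. We have $\|a_Tr_\theta\xi\|\ge\|a_Tr_\theta\bar\xi\|$. So the $\hat\nu$-mean of the logarithmic volume expansion of the $m$-plane is at least $\chi$.

Its Birkhoff averages are at most $\chi$. Hence they equal $\chi$ almost surely, both forward and backward. By Oseledets' theorem, the backward rate forces the $m$-plane to be $U(Y')$. Thus $(Y',U(Y'))$ lies in the support of the projection of $\hat\nu$ for almost every $Y'$, which proves the lemma.
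\end{proof}

Let $\widetilde U(Y')=U(Y')\oplus\R\,\Im\omega'$. This is the sum of the top $m+1$ Oseledets lines in $H^1(Y',Z;\R)$.

\begin{lemma}\label{lem:transverse}
For almost every $Y'$ near $Y_0$, evaluation on the $\gamma_e$ maps $\widetilde U(Y')$ onto $\R^E$.
\end{lemma}

\begin{proof}
Let $\mathcal R(Y')$ be the smallest rational subspace of $\bigwedge^{m+1}H^1(Y',Z;\R)$ that contains the line $\bigwedge^{m+1}\widetilde U(Y')$. It is $a_t$-equivariant, and takes countably many values in each chart.

We apply Hopf's argument. By Lusin's theorem, $\mathcal R$ is locally constant on a compact set of measure greater than $\frac12$. Two Birkhoff generic points on one local strong stable leaf visit this set simultaneously at arbitrarily large times, and their distance tends to zero along these visits. So they have the same $\mathcal R$. The same holds on strong unstable leaves. By the local product structure of $\nu$, the bundle $\mathcal R$ agrees almost everywhere with a flat subbundle. Hence it is $\mathbf G$-invariant.

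Suppose that the evaluation is not onto. Then contraction with $\bigwedge_e\gamma_e$ kills the line. This contraction is rational, so it kills $\mathcal R(Y')$, and hence the whole $\mathbf G$-orbit of the line. Since $\dim p(\widetilde U)=2N+1$, this contradicts Lemma~\ref{lem:linear}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:planting}}
We work in a period chart around $Y_0$ in which the $\gamma_e$ persist. A weak unstable leaf is obtained by fixing $\Im\omega$ up to a positive factor. The space $\widetilde U$ belongs to the backward Oseledets filtration, so it is almost everywhere constant on almost every such leaf.

By Fubini's theorem, we can choose a leaf very close to $Y_0$ on which almost every point has the same $\widetilde U$ and satisfies Lemmas~\ref{lem:limit} and~\ref{lem:transverse}. This leaf contains an area-one surface $(Y_*,\omega_*)$ whose real periods are those of $Y_0$. On $Y_*$, all the $\gamma_e$ are vertical.

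The space $\widetilde U$ contains $\Im\omega_*$ and is symplectically orthogonal to it. So $\widetilde U\cap\mathbf V$ is a complement to $\Im\omega_*$ in $\widetilde U$, which varies continuously along the leaf. Denote its value at $Y_*$ by $U_*$. By Lemma~\ref{lem:limit}, there is a sequence
$$
(Y_j,L_j)=a_{t_j}r_{\theta_j}(Y,L_0)\longrightarrow(Y_*,U_*),\qquad t_j\ge0.
$$

On the period chart, define
$$
\Psi(\omega')=\left(\frac{\Re\omega'(\gamma_e)}{\Im\omega'(\gamma_e)}\right)_{e\in E}\in\R^E/\R(1,\ldots,1).
$$
It vanishes exactly when the $\gamma_e$ are parallel. Its derivative at $Y_*$ is onto on $\widetilde U$ and kills $\Im\omega_*$, so it is onto on $U_*$. By the implicit function theorem, there are $w_j\in L_j$ with $w_j\to0$ and $\Psi(Y_j+w_j)=0$.

Let $w_j'\in L_0$ be the preimage of $w_j$. Under parallel transport, we have $\Re w_j=e^{t_j}\Re(e^{\ii\theta_j}w_j')$. By Lemma~\ref{lem:cocycle}(3), the Hodge norms satisfy
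$$
\|p\Re(e^{\ii\theta_j}w_j')\|_Y\le\|p\Re w_j\|_{Y_j}\longrightarrow0.
$$
By~\eqref{equ:noreal}, it follows that $w_j'\to0$.

So $Y+w_j'$ is the holonomy cover of a sphere $X_j\in\mathcal F$, and $X_j\to X$ after undoing the rescaling. The element $a_{t_j}r_{\theta_j}$ maps the segment from $Y$ to $Y+w_j'$ onto the segment from $Y_j$ to $Y_j+w_j$. Hence $Y+w_j'$ carries parallel saddle connections that meet as prescribed by $\Gamma$. The closed vertex lies at a zero of order $b-2$, hence over $x_1$. Their projections form a realization of $\Gamma$ on $X_j$, which is free by~\eqref{equ:everypath}.
\qed

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $c$, $b$ and $\Gamma$ from Theorem~\ref{thm:network}, and put $n_0=4|E|+6$. Let $n\ge n_0$, and let $\mathcal F$ be $\mathcal P_n$ or $\mathcal X_n$. For $j\ge1$, define
$$
\mathcal U_j=\big\{X\in\mathcal F\mid N^{sc}(X,R)>jR^{2+c}\text{ for some }R\ge j\big\}.
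$$
This set is open, because finitely many saddle connections persist under small deformations.

We show that it is dense. By Theorem~\ref{thm:planting}, every nonempty open subset of $\mathcal F$ contains a sphere with a free realization of $\Gamma$. Using freeness, we perturb this sphere, keeping all the bends zero, so that $\ell$ lies in the dense set of Theorem~\ref{thm:network}. The realization remains free. Choose $R\ge j$ with
$$
N(\Gamma,\ell,R)>2|E|\,j\,(2R)^{2+c}.
$$
Lemma~\ref{lem:realization} then gives a point of $\mathcal U_j$ in the chosen open set.

By Baire's theorem, $\bigcap_j\mathcal U_j$ is a dense $G_\delta$ subset of $\mathcal F$. It has the required property.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $N_G(j)$ be the number of generalized diagonals with at most $j$ segments. For a convex polygon, we have $p_G(m)=\sum_{j<m}N_G(j)$ by~\cite[Theorem~1.1]{CHT}. Hence $p_G(2m)\ge mN_G(m)$. A billiard path of length $R\ge1$ has $O(R)$ segments. So (1) follows from Theorem~\ref{thm:main}.

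For (2), positivity of the curvature gap is an open and dense condition in~\eqref{equ:family}. By~\cite{Tro}, the space $\mathcal X_n$ is the product of the space of curvature vectors with $\mathcal M_{0,n}\times\R_{>0}$. By the Kuratowski--Ulam theorem, for generic $\underline k$ some $X\in\mathbb P\Omega(\underline k)$ satisfies the conclusion of Theorem~\ref{thm:main}. The function $N^{sc}(\cdot,R)$ is lower semicontinuous, and Thurston's measure has full support. So its $L^\infty$ norm is at least $N^{sc}(X,R)$.
\end{proof}

\end{document}
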